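\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\defn}[1]{{\sf #1}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bb}[1]{\mathbf{#1}}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title{On the Hurwitz action in braid groups and Artin--Tits groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no algorithm decides whether two decompositions of a braid on ten strands into half twists lie in the same Hurwitz orbit. Hence the dual Matsumoto problem is undecidable in every irreducible spherical Artin--Tits group of rank at least ten. We prove the same for the braid monodromies of symplectic cuspidal plane curves and for the monodromies of Lefschetz pencils, which answers a question of Auroux. As a consequence, there is a simply connected symplectic $4$-manifold which cannot be recognized among symplectic $4$-manifolds.
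\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the dual approach, a Coxeter group is generated by all of its reflections. This point of view was developed by Birman, Ko and Lee \cite{BKL98} in type $A$ and by Bessis \cite{Be03} and Brady and Watt \cite{BW02} in general, in order to understand the corresponding Artin--Tits group. The braid relations are replaced by the \defn{dual braid relations} $ab=ca$, where $c=aba^{-1}$. One then looks for a substitute for Matsumoto's Lemma: when can two decompositions of the same element be transformed into each other by these relations? We call this the \defn{dual Matsumoto problem}.

It is a problem about a group action. For any group $G$, the braid group $\B_n$ acts on $G^n$ by
\[
\sigma_i\cdot(g_1,\dots,g_n)=(g_1,\dots,g_{i-1},\,g_ig_{i+1}g_i^{-1},\,g_i,\,g_{i+2},\dots,g_n).
\]
This is the \defn{Hurwitz action}, and two tuples in the same orbit are \defn{Hurwitz equivalent}. A tuple with product $g$ is a \defn{decomposition} of $g$.

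In a finite Coxeter group the situation is well understood. Baumeister, Gobet, Roberts and Wegener \cite{BGRW17} proved that the reduced decompositions of an element into reflections form a single orbit exactly when one of them generates a parabolic subgroup. For Coxeter elements of arbitrary Coxeter groups see \cite{BDSW14}, and for later developments see \cite{LR16,We20,We26}.

The geometric applications of the Hurwitz action, recalled in the introduction of \cite{BGRW17}, take place one level higher, in the Artin--Tits group. Call a conjugate of a standard generator of this group a \defn{braid reflection}; in type $A$ it is a \defn{half twist}. The braid monodromy of a plane curve with nodes and cusps is a tuple of powers of half twists, and its Hurwitz orbit determines the topology of the curve \cite{Mo81,KT00,KK03}. In the same way, Lefschetz pencils, which exist on all closed integral symplectic $4$-manifolds \cite{Do99}, are described by Hurwitz orbits of tuples of Dehn twists.

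Two extreme cases are known. If all entries are atoms of one dual braid monoid of spherical type, then tuples with the same product are Hurwitz equivalent, because the monoid embeds in the group \cite{Be03}. If the entries are arbitrary braids on at least five strands, then Hurwitz equivalence is undecidable, by a theorem of Liberman and Teicher \cite{LT05}. The tuples that come from geometry lie between these extremes. Auroux \cite{Au06} asked whether Hurwitz equivalence is decidable for decompositions into Dehn twists, and discussed the parallel classification problem for braid monodromies. As far as we know, decidability has remained open in both settings.

The purpose of this paper is to settle these problems. Our first result concerns the dual Matsumoto problem.

\begin{theorem}\label{th:main1}
There is a tuple $\bb d_*$ of half twists in $\B_{10}$ such that no algorithm decides whether a given tuple of half twists is Hurwitz equivalent to $\bb d_*$. This remains true if the input has the same product as $\bb d_*$ and the same image in the symmetric group.

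The same holds for braid reflections in every Artin--Tits group whose diagram has a full subdiagram of type $A_9$, and in particular in every irreducible spherical Artin--Tits group of rank at least $10$.
\end{theorem}

A \defn{cuspidal decomposition} is a decomposition of the full twist $\Delta_n^2\in\B_n$ whose entries are conjugates of $\sigma_1$, $\sigma_1^2$ or $\sigma_1^3$. These are the braid monodromies of the Hurwitz curves of degree $n$ in $\PP^2$ with ordinary nodes and cusps, and such curves can be taken to be symplectic \cite{Mo94,KK03}. Here it is natural to allow simultaneous conjugation of all entries as well.

\begin{theorem}\label{th:main2}
There is a cuspidal decomposition $\bb c_*$ such that no algorithm decides whether a given cuspidal decomposition, on the same number of strands, is Hurwitz equivalent to $\bb c_*$. The same holds for Hurwitz equivalence up to simultaneous conjugation.
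\end{theorem}

Let $\Sigma$ be a compact oriented surface with nonempty boundary. A decomposition of the product of the boundary twists of $\Sigma$ into positive Dehn twists defines a Lefschetz pencil on a closed $4$-manifold. We call it a \defn{pencil decomposition}.

\begin{theorem}\label{th:main3}
There are a surface $\Sigma$ and a pencil decomposition $\bb t_*$ on $\Sigma$, with simply connected total space, such that no algorithm decides whether a given pencil decomposition on $\Sigma$ is Hurwitz equivalent to $\bb t_*$. The same holds up to simultaneous conjugation, and for the Lefschetz fibrations over $S^2$ obtained by capping off the boundary. All vanishing cycles can be taken to be nonseparating.
\end{theorem}

The proof gives a symplectic version of Markov's theorem \cite{Ma58}.

\begin{corollary}\label{cor:symplectic}
There is a closed simply connected symplectic $4$-manifold $M_*$ such that no algorithm decides whether a symplectic $4$-manifold, given by a Lefschetz pencil, is symplectomorphic to $M_*$. Neither can one decide whether it is diffeomorphic to $M_*$.
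\end{corollary}

Every finitely presented group is the fundamental group of a symplectic $4$-manifold \cite{Go95}, but this alone does not give these results. One has to show that when the group happens to be trivial, the decomposition can be brought to one fixed form by Hurwitz moves. The argument of \cite{LT05}, which rests on Mihailova's subgroups of a product of two free groups \cite{Mi58}, does not apply either, since the generators of these subgroups are not half twists.

All three theorems come from one construction. We use $n$ half twists whose product exchanges two cables of $n$ strands. Two consecutive copies of this tuple form a block which can be moved around its conjugates by Hurwitz moves. This lets an arbitrary braid, acting inside one cable, be carried by a tuple of half twists, and we apply it to braids satisfying Mihailova's conjugation relations.

Several ingredients have precedents. Conjugating a part of a monodromy is a technique of Moishezon \cite{Mo94}; see also \cite{ADK03,Au05}. Positive decompositions of mapping classes that swap two subsurfaces are used in \cite{BV16}. For $m=2$, a formula of the kind given in Proposition~\ref{prop:multiply} is due to Kulikov \cite{Ku04}. The spare relator in Proposition~\ref{prop:trivial} is Markov's device.

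We do not claim that our curves are algebraic; in a fixed degree, algebraic curves give only finitely many classes of braid monodromies. Also, our tuples generate proper subgroups, so the closest analogue of the setting of \cite{BGRW17} is left open.

\begin{question}
Is Hurwitz equivalence decidable for tuples of half twists which generate the whole braid group?
\end{question}

The paper is organized as follows. In Section~\ref{sec:hurwitz} we fix notation and recall the invariant that separates orbits. The exchange of two cables is studied in Section~\ref{sec:swap}, and in Section~\ref{sec:pres} we use it to attach a decomposition to a group presentation. Theorem~\ref{th:main1} is proved in Section~\ref{sec:proof1}. Section~\ref{sec:cover} collects what we need on branched coverings, and the remaining results are proved in Section~\ref{sec:proof2}.

\section{Decompositions and Hurwitz action}\label{sec:hurwitz}

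\subsection{Moving blocks}
We write $(\bb a,\bb b)$ for the concatenation of two tuples, $\bb a^k$ for the concatenation of $k$ copies of $\bb a$, and $g\bb ag^{-1}$ for entrywise conjugation. Hurwitz equivalence is denoted by $\sim$. The \defn{full twist} $\Delta_n^2=(\sigma_{n-1}\cdots\sigma_1)^n$ is central in $\B_n$. The free group on $x_1,\dots,x_n$ is denoted by $F_n$, and $[g,h]=ghg^{-1}h^{-1}$.

\begin{lemma}\label{lem:blocks}
Let $\bb a$ and $\bb b$ be tuples in a group, with products $\alpha$ and $\beta$. The positive and the negative crossing of the two blocks of strands send $(\bb a,\bb b)$ to
\[
(\alpha\bb b\alpha^{-1},\bb a)\quad\text{and}\quad(\bb b,\beta^{-1}\bb a\beta),
\]
respectively. The full twist sends $\bb a$ to $\alpha\bb a\alpha^{-1}$.
\end{lemma}

\begin{proof}
For the crossings, move the entries one at a time. For the full twist, note that $\sigma_{n-1}\cdots\sigma_1$ sends $(g_1,\dots,g_n)$ to $g_1(g_2,\dots,g_n,g_1)g_1^{-1}$, and apply this $n$ times.
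\end{proof}

\subsection{Colourings}
The Hurwitz action enters in two ways: we let it act on tuples of braids, and we let these braids act on tuples in another group.

\begin{definition}
Let $\bb b$ be a tuple of elements of $\B_n$. A \defn{colouring} of $\bb b$ in a group $G$ is an element of $G^n$ which is fixed by every entry of $\bb b$. We denote by $\pi(\bb b)$ the quotient of $F_n$ by the relations saying that $(x_1,\dots,x_n)$ is a colouring of $\bb b$.
\end{definition}

The Hurwitz action commutes with group homomorphisms. Hence the image of a colouring under a homomorphism is a colouring, and colourings in $G$ correspond to homomorphisms $\pi(\bb b)\to G$.

\begin{lemma}\label{lem:invariant}
Hurwitz equivalent tuples of braids have the same colourings. If $\bb b\sim\beta\bb b'\beta^{-1}$ for some braid $\beta$, then $\pi(\bb b)\cong\pi(\bb b')$.
\end{lemma}

\begin{proof}
The Hurwitz action does not change the subgroup generated by a tuple. The map $C\mapsto\beta\cdot C$ is a bijection from the colourings of $\bb b'$ in $G$ to those of $\beta\bb b'\beta^{-1}$, and it is natural in $G$.
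\end{proof}

Let $\tau=\beta\sigma_1\beta^{-1}$ be a half twist and let $C\in G^n$. We call the first two entries $a,b$ of $\beta^{-1}\cdot C$ the \defn{end colours} of $\tau$. A direct computation shows that
\begin{equation}\label{eq:ends}
\tau\cdot C=C\iff a=b,\qquad \tau^2\cdot C=C\iff ab=ba,\qquad \tau^3\cdot C=C\iff aba=bab.
\end{equation}

\subsection{Cables}
Divide $mn$ strands into $m$ consecutive \defn{cables} of $n$ strands. For $h\in\B_n$, let $h^{(j)}\in\B_{mn}$ be the copy of $h$ on the $j$th cable. Put $T_j=(\Delta_n^2)^{(j)}$, and let $\chi_j$ be the positive crossing of the cables $j$ and $j+1$. We use the standard relations
\begin{equation}\label{eq:cable}
\chi_jh^{(j)}=h^{(j+1)}\chi_j,\qquad \chi_jh^{(j+1)}=h^{(j)}\chi_j,\qquad
\Delta_{mn}^2=(\chi_1\cdots\chi_{m-1})^m\,T_1\cdots T_m.
\end{equation}
Braids on different cables commute, and $\chi_j$ commutes with $h^{(k)}$ for $k\neq j,j+1$.

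\section{Exchanging two cables}\label{sec:swap}

\subsection{A decomposition into $n$ half twists}
For $1\le i\le n$ define elements of $\B_{2n}$ by
\[
\mu_i=\sigma_{n+i-1}\sigma_{n+i-2}\cdots\sigma_{i+1},\qquad \tau_i=\mu_i\sigma_i\mu_i^{-1}.
\]
Thus $\tau_i$ is the generator of Birman, Ko and Lee that joins the strands $i$ and $n+i$. Set
\[
\bb y=(\tau_1,\dots,\tau_n),\qquad\rho=\tau_1\cdots\tau_n.
\]

\begin{lemma}\label{lem:swap}
\begin{enumerate}
\item[(a)] We have $\rho=\chi_1T_2^{-1}$. In particular $\rho h^{(1)}\rho^{-1}=h^{(2)}$ and $\rho h^{(2)}\rho^{-1}=h^{(1)}$ for all $h\in\B_n$.
\item[(b)] The colourings of $\bb y$ in a group $G$ are the tuples $(C,C)$ with $C\in G^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $\lambda_i=\mu_i\sigma_i$. Then $\tau_i=\lambda_i\mu_i^{-1}$ and $\chi_1=\lambda_1\cdots\lambda_n$. For $i<n$, the braid relations give $\sigma_k\lambda_{i+1}=\lambda_{i+1}\sigma_{k+1}$ whenever $i+1\le k\le n+i-1$. Hence $\mu_i\lambda_{i+1}=\lambda_{i+1}\mu_{i+1}$. By induction on $i$ we get
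\[
\tau_1\cdots\tau_i=\lambda_1\cdots\lambda_i\,\mu_i^{-i}.
\]
As $\mu_n^n=T_2$, the case $i=n$ is the first assertion. The second follows from \eqref{eq:cable}, because $T_2$ commutes with $h^{(1)}$ and $h^{(2)}$.

(b) The braid $\mu_i^{-1}$ moves the entry in position $n+i$ to position $i+1$ without changing it, and it does not affect position $i$. So the end colours of $\tau_i$ are the entries in positions $i$ and $n+i$, and \eqref{eq:ends} applies.
\end{proof}

\begin{example}
For $n=2$ we have $\bb y=(\sigma_2\sigma_1\sigma_2^{-1},\,\sigma_3\sigma_2\sigma_3^{-1})$ and $\rho=\sigma_2\sigma_1\sigma_3\sigma_2\cdot\sigma_3^{-2}$. Conjugation by $\rho$ interchanges $\sigma_1$ and $\sigma_3$.
\end{example}

\subsection{Mobile blocks}
For $h\in\B_n$ put $\bb y(h)=h^{(1)}\bb y\,(h^{(1)})^{-1}$, and let $\rho(h)$ be the product of this tuple. By Lemma~\ref{lem:swap} we have
\begin{equation}\label{eq:rho}
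\rho(h)=h^{(1)}(h^{-1})^{(2)}\rho,\qquad\rho(h)^2=\rho^2,
\end{equation}
and $(C,C)$ is a colouring of $\bb y(h)$ if and only if $h\cdot C=C$. For $h_1,\dots,h_s\in\B_n$ define
\[
\bb p(h_1,\dots,h_s)=\big(\bb y(h_1)^2,\dots,\bb y(h_s)^2\big).
\]
This is a tuple of $2ns$ half twists. Its product is $\rho^{2s}$, whatever the $h_i$ are.

For a subset $H\subseteq\B_n$ containing $1$, consider the subgroup
\[
L(H)=\big\{k\in\B_n\ \big|\ k^{(1)}\in\langle\rho(h)\mid h\in H\rangle\big\}.
\]
The next result supplies all the Hurwitz moves that we shall need.

\begin{proposition}\label{prop:mobile}
Let $H\subseteq\B_n$ contain $1$.
\begin{enumerate}
\item[(a)] The group $L(H)$ is normalized by $H$. It contains $[g,h]$ whenever $g,h,gh\in H$.
\item[(b)] Suppose that every element of $H$ occurs among the $h_i$ with $i\ne j$. Then for all $k\in L(H)$,
\[
\bb p(h_1,\dots,h_j,\dots,h_s)\sim\bb p(h_1,\dots,kh_j,\dots,h_s).
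\]
\end{enumerate}
\end{proposition}

\begin{proof}
(a) For $h\in H$ put $\kappa_h=\rho(h)\rho(1)^{-1}=h^{(1)}(h^{-1})^{(2)}$. Both assertions follow from the identities
\[
\kappa_hk^{(1)}\kappa_h^{-1}=(hkh^{-1})^{(1)},\qquad\kappa_{gh}\kappa_g^{-1}\kappa_h^{-1}=[g,h]^{(1)}.
\]

(b) Let $\bb q$ be any tuple in $\B_{2n}$ with product $\rho^2$, and let $h\in\B_n$. By \eqref{eq:rho}, the product of $\bb q$ is the square of the product of $\bb y(h)$. Hence Lemma~\ref{lem:blocks} gives
\[
(\bb y(h),\bb q)\sim\big(\bb q,\,\rho(h)^{-2}\bb y(h)\rho(h)^2\big)\sim(\bb q,\bb y(h)).
\]
So $\bb q$ can pass $\bb y(h)$ with neither block being changed. The tuple $\rho(h)\bb q\rho(h)^{-1}$ also has product $\rho^2$, and therefore
\[
(\bb y(h),\bb q)\sim\big(\rho(h)\bb q\rho(h)^{-1},\bb y(h)\big)\sim\big(\bb y(h),\rho(h)\bb q\rho(h)^{-1}\big).
\]
Now start with $\bb q=\bb y(h_j)^2$. We can move this block next to any $\bb y(h)$ with $h\in H$, conjugate it by $\rho(h)^{\pm1}$, repeat this as often as we like, and move it back to its place. The other blocks are unchanged. In particular we can conjugate $\bb q$ by $k^{(1)}$, which turns it into $\bb y(kh_j)^2$.
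\end{proof}

\subsection{Decompositions of the full twist}
Let $\bb y_j$ be the copy of $\bb y$ on the cables $j$ and $j+1$. For a cuspidal decomposition $\bb f$ on $n$ strands, let $\bb f^{(j)}$ be its copy on the $j$th cable. For $m\ge2$ define the following tuple in $\B_{mn}$:
\[
\bb f^{[m]}=\big((\bb y_1,\dots,\bb y_{m-1})^m,\ (\bb f^{(1)})^m,\dots,(\bb f^{(m)})^m\big).
\]

\begin{proposition}\label{prop:multiply}
The tuple $\bb f^{[m]}$ is a cuspidal decomposition. Its colourings are the tuples $C^m=(C,\dots,C)$, where $C$ is a colouring of $\bb f$.
\end{proposition}

\begin{proof}
Put $\chi=\chi_1\cdots\chi_{m-1}$. By Lemma~\ref{lem:swap} and \eqref{eq:cable}, the product of $(\bb y_1,\dots,\bb y_{m-1})$ is
\[
\chi_1T_2^{-1}\chi_2T_3^{-1}\cdots\chi_{m-1}T_m^{-1}=\chi\,T_m^{1-m}.
\]
Conjugation by $\chi$ permutes the $T_j$ cyclically. Hence the $m$th power of this element is $\chi^m(T_1\cdots T_m)^{1-m}$. The remaining entries of $\bb f^{[m]}$ have product $(T_1\cdots T_m)^m$, so the total product is $\Delta_{mn}^2$ by \eqref{eq:cable}. The colourings are given by Lemma~\ref{lem:swap}(b).
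\end{proof}

\section{Decompositions attached to presentations}\label{sec:pres}

Fix integers $e\ge d\ge1$ and put $n=d+e$. We write an element of $G^n$ as $(A,B)$, where $A=(a_1,\dots,a_d)$ and $B=(b_1,\dots,b_e)$. We call it \defn{balanced} if
\[
b_1\cdots b_e=1\quad\text{and}\quad b_i=a_i\ \text{ for }1\le i\le d.
\]
For $u\in F_d$, let $u(A)\in G$ be the image of $u$ under $x_i\mapsto a_i$.

\begin{lemma}\label{lem:push}
There are pure braids $\delta_1,\dots,\delta_d\in\B_n$ and a homomorphism $p$ from $F_d$ to the pure braid group on $n$ strands with the following properties.
\begin{enumerate}
\item[(a)] We have $\delta_i\,p(u)\,\delta_i^{-1}=p(x_iux_i^{-1})$ for all $i$ and all $u\in F_d$.
\item[(b)] Each $\delta_i$ fixes every balanced tuple.
\item[(c)] The braid $p(u)$ fixes a balanced tuple $(A,B)$ if and only if $u(A)$ commutes with all entries of $B$.
\end{enumerate}
\end{lemma}

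\begin{proof}
Take the pure braid $\sigma_d\cdots\sigma_{i+1}\sigma_i^2\sigma_{i+1}^{-1}\cdots\sigma_d^{-1}\in\B_{d+1}$ and replace its last strand by $e$ parallel strands. Call the result $p(x_i)$. This defines a homomorphism $p$, whose image commutes with every braid on the last $e$ strands.

Assume that $B$ has product $1$. By Lemma~\ref{lem:blocks}, the braid $p(x_i)$ first moves the block $B$ next to $a_i$ without changing any entry. It then conjugates $B$ by $a_i$ and moves it back. Hence
\begin{equation}\label{eq:push}
p(u)\cdot(A,B)=\big(A,\ u(A)\,B\,u(A)^{-1}\big)\qquad\text{for all }u\in F_d.
\end{equation}
This proves (c).

Next consider the pure braid $\gamma=\sigma_1\cdots\sigma_{e-1}\sigma_{e-1}\cdots\sigma_1\in\B_e$. Its right half sends $B$ to $(b_1b_2b_1^{-1},\dots,b_1b_eb_1^{-1},b_1)$. Its left half brings the last entry to the front and conjugates it by the product of the others, which is $b_1^{-1}$. Thus $\gamma\cdot B=b_1Bb_1^{-1}$, and so $\gamma^{-1}\cdot B=b_1^{-1}Bb_1$. The braid $\eta_i=\sigma_1^{-1}\cdots\sigma_{i-1}^{-1}$ moves $b_i$ to the front without changing it. Since the Hurwitz action commutes with conjugation, the pure braid $q_i=\eta_i^{-1}\gamma^{-1}\eta_i$ sends $B$ to $b_i^{-1}Bb_i$.

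We regard $q_i$ as a braid on the last $e$ strands and put $\delta_i=p(x_i)q_i$. Then (a) holds because $q_i$ commutes with $p(u)$, and (b) follows from \eqref{eq:push}.
\end{proof}

\begin{definition}\label{def:d}
For $r\in F_d$ let $\bb h(r)=\big(p(r),\delta_1p(r),\dots,\delta_dp(r)\big)$. For a list $r_1,\dots,r_t$ of elements of $F_d$ put
\[
\bb d(r_1,\dots,r_t)=\bb p\big(\bb h(1),\bb h(r_1),\dots,\bb h(r_t)\big).
\]
\end{definition}

This is a tuple of half twists in $\B_{2n}$, and it can be computed from the words $r_j$. Its length and its product depend only on $t$. So does its image in $\Sym_{2n}$, since the entries of $\bb h(r)$ are pure. The tuple begins with the block $\bb y(1)=\bb y$.

\begin{proposition}\label{prop:relators}
\begin{enumerate}
\item[(a)] Let $E$ be the normal closure in $F_d$ of the $r_i$ with $i\neq j$, and let $k\in[F_d,E]$. Then
\[
\bb d(r_1,\dots,r_j,\dots,r_t)\sim\bb d(r_1,\dots,kr_j,\dots,r_t).
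\]
\item[(b)] Let $C=(A,B)$ be balanced. Then $(C,C)$ is a colouring of $\bb d(r_1,\dots,r_t)$ if and only if each $r_i(A)$ commutes with all entries of $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $H$ be the set of entries of $\bb h(1)$ and of the $\bb h(r_i)$ with $i\ne j$. It contains $1$ and all the $\delta_l$. By Proposition~\ref{prop:mobile}(a) and Lemma~\ref{lem:push}(a), the subgroup $p^{-1}(L(H))$ is normal in $F_d$. For $i\ne j$, the braids $\delta_l$, $p(r_i)$ and $\delta_lp(r_i)$ lie in $H$, so $L(H)$ contains
\[
[\delta_l,p(r_i)]=p([x_l,r_i]).
\]
These $r_i$ are therefore central modulo $p^{-1}(L(H))$, which means that $p([F_d,E])\subseteq L(H)$.

The entries of $\bb h(kr_j)$ are obtained from those of $\bb h(r_j)$ by left multiplication by $p(k)$ or by $\delta_lp(k)\delta_l^{-1}$. All these elements lie in $L(H)$. It remains to apply Proposition~\ref{prop:mobile}(b) to each of the $d+1$ entries.

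(b) The tuple $(C,C)$ is a colouring if and only if $C$ is fixed by all the braids $\delta_l$, $p(r_i)$ and $\delta_lp(r_i)$. Now use Lemma~\ref{lem:push}(b) and (c).
\end{proof}

\section{The proof of Theorem~\ref{th:main1}}\label{sec:proof1}

\subsection{A family of test groups}
We use the following form of the Adian--Rabin construction \cite[Lemma~3.6]{Mil92}. Let $V$ be a group given by a finite presentation with generators $z_1,\dots,z_l$, and let $y$ be a word in these. Define $\Lambda(V,y)$ by adding generators $a,b,c$ and relations
\begin{align*}
a^{-1}ba&=c^{-1}b^{-1}cbc, & a^{-2}b^{-1}aba^2&=c^{-2}b^{-1}cbc^2,\\
a^{-3}[y,b]a^3&=c^{-3}bc^3, & a^{-3-i}z_iba^{3+i}&=c^{-3-i}bc^{3+i}\quad(1\le i\le l).
\end{align*}
Then $\Lambda(V,y)$ is generated by $b$ and $ca^{-1}$. It is trivial if $y=1$ in $V$, and it contains $V$ otherwise.

By the theorem of Novikov and Boone there is a finitely presented group $U$ with unsolvable word problem. Taking a free product, we may assume that $U$ contains $F_2$. From now on, $w$ denotes a word in the generators of $U$.

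\begin{lemma}\label{lem:test}
There are a finitely presented perfect group $P$ with two generators $\xi_1,\xi_2$, and a computable family of words $v_w$ in $\xi_1,\xi_2$, with the following property. The quotient $P_w$ of $P$ by the normal closure of $v_w$ is trivial if $w=1$ in $U$, and it contains $F_2$ otherwise.
\end{lemma}

\begin{proof}
Let $V=U*\langle y\rangle$, generated by $y$ and the generators of $U$, and put $P=\Lambda(V,y)$. In the abelianization of $P$, the four kinds of relations give $b=c$, $a=c$, $b=1$ and $z_i=1$. So $P$ is perfect. Let $v_w$ be the word $y^{-1}w$, rewritten in $\xi_1=b$ and $\xi_2=ca^{-1}$. Then $P_w=\Lambda(V_w,y)$, where $V_w$ is obtained from $V$ by adding the relation $y=w$. This is a presentation of $U$ in which $y$ represents $w$.
\end{proof}

\subsection{The reduction}\label{sub:reduction}
We set up the reduction in the generality needed later. Suppose that we are given $N\ge1$ and a surjection onto a wreath product,
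\[
\psi\colon F_d\longrightarrow P\wr\Sym_N=P^N\rtimes\Sym_N.
\]
Let $\theta\colon F_d\to\Sym_N$ and $\psi_w\colon F_d\to P_w\wr\Sym_N$ be the induced surjections, and put $K=\ker\theta$.

Since $P\wr\Sym_N$ is finitely presented, the kernel of $\psi$ is the normal closure of a finite list $R$. Since $\psi(K)=P^N$ is perfect, we can fix $u_1,u_2\in[F_d,K]$ with $\psi(u_i)=(\xi_i,1,\dots,1)$. Put
\[
r_w=v_w(u_1,u_2)\in[F_d,K].
\]
The normal closure of $R$ and $r_w$ is the kernel of $\psi_w$. In particular it equals $K$ if $w=1$ in $U$. Write $r_*$ for the element $r_w$ attached to the empty word. For any fixed $e\ge d$, define
\[
\bb d_w=\bb d(R,r_w,1),\qquad\bb d_*=\bb d(R,1,r_*).
\]
The map $w\mapsto\bb d_w$ is computable, because $R$, $u_1$ and $u_2$ do not depend on $w$.

\begin{proposition}\label{prop:trivial}
If $w=1$ in $U$, then $\bb d_w\sim\bb d_*$.
\end{proposition}

\begin{proof}
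Each of the lists $(R,r_w)$ and $(R,r_*)$ has normal closure $K$, and $r_*,r_w^{-1}\in[F_d,K]$. Applying Proposition~\ref{prop:relators}(a) twice, we get
\[
\bb d(R,r_w,1)\sim\bb d(R,r_w,r_*)\sim\bb d(R,1,r_*).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main1}]
Take $N=1$, $d=2$, $e=3$ and $\psi(x_i)=\xi_i$. Then $\bb d_w$ and $\bb d_*$ are tuples of half twists in $\B_{10}$, with the same product and the same image in $\Sym_{10}$. We claim that $\bb d_w\sim\bb d_*$ if and only if $w=1$ in $U$.

One direction is Proposition~\ref{prop:trivial}. For the other, let $w\ne1$ and consider the balanced tuple
\[
C=\big(\xi_1,\xi_2,\ \xi_1,\xi_2,(\xi_1\xi_2)^{-1}\big)\in P_w^5.
\]
The words in $R$ and the word $r_w$ are trivial in $P_w$. By Proposition~\ref{prop:relators}(b), the tuple $(C,C)$ is a colouring of $\bb d_w$. On the other hand, $r_*$ normally generates the nonabelian group $P_w$, so it is not central there. Hence $(C,C)$ is not a colouring of $\bb d_*$, and the claim follows from Lemma~\ref{lem:invariant}. An algorithm as in the theorem would therefore solve the word problem in $U$.

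A full subdiagram of type $A_9$ defines a subgroup isomorphic to $\B_{10}$ \cite{vdL83}, whose half twists are braid reflections of the ambient group. The Hurwitz orbit of a tuple in this subgroup stays in the subgroup, so the second statement follows from the first. The irreducible spherical diagrams of rank $n\ge10$ are $A_n$, $B_n$ and $D_n$, and each of them contains $A_9$.
\end{proof}

\begin{remark}
One can enumerate a Hurwitz orbit. So the theorem also shows that the number of moves needed to pass from $\bb d_*$ to an equivalent tuple has no computable bound in terms of the size of that tuple.
\end{remark}

\section{Branched coverings}\label{sec:cover}

To complete $\bb d_w$ to a decomposition of the full twist, we need a cuspidal decomposition with many colourings. We obtain it from the branch curve of a surface with large fundamental group.

\subsection{Wreath products}
Let $\Gamma$ be a group and let $N\ge3$. We view $\Gamma\wr\Sym_N$ as the group of monomial $N\times N$ matrices over $\Gamma$. A \defn{reflection} of $\Gamma\wr\Sym_N$ is a conjugate of a transposition. Such a matrix has entries $g$ and $g^{-1}$ in two positions $(i,j)$ and $(j,i)$, and entries $1$ in the other diagonal positions. Two reflections commute if their transpositions are disjoint, and they satisfy $aba=bab$ if their transpositions share exactly one letter.

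We call a subgroup $\Omega\subseteq\Gamma\wr\Sym_N$ \defn{full} if it is transitive on $\{1,\dots,N\}$ and every element of $\Gamma$ is the $(1,1)$-entry of some element of $\Omega$.

\begin{lemma}\label{lem:wreath}
Let $\Omega\subseteq\Gamma\wr\Sym_N$ be a full subgroup generated by reflections.
\begin{enumerate}
\item[(a)] If $\Gamma$ is perfect, then $\Omega=\Gamma\wr\Sym_N$.
\item[(b)] If $\Omega\cap\Gamma^N$ lies in the second centre of $\Omega$, then $\Gamma$ is trivial.
\end{enumerate}
\end{lemma}

\begin{proof}
The transpositions of the generating reflections form a connected graph on $\{1,\dots,N\}$. After conjugating by a diagonal matrix, we may assume that the reflections along a spanning tree are permutation matrices. Then $\Sym_N\subseteq\Omega$. Let $S\subseteq\Gamma$ be the set of entries of the generating reflections. It generates $\Gamma$, since $\Omega$ is full. For $g\in S$, multiplying a reflection by its transposition and permuting the coordinates shows that
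\[
D_g=\diag(g,g^{-1},1,\dots,1)\in\Omega.
\]

(a) The elements $k\in\Gamma$ with $\diag(k,1,\dots,1)\in\Omega$ form a subgroup, which is normalized by $S$. For $g,h\in S$ it contains $[g,h]$, as one sees from the commutator of $D_g$ and $\diag(h,1,h^{-1},1,\dots,1)$. So this subgroup contains $[\Gamma,\Gamma]=\Gamma$.

(b) The commutator of $D_g$ and the transposition $(1\,3)$ is $\diag(g,1,g^{-1},1,\dots,1)$. By assumption it is central in $\Omega$. Thus it commutes with $(1\,2)$, and $g=1$.
\end{proof}

Such subgroups arise from coverings. Let $\widetilde Y\to Y$ be a connected unbranched covering with $N$ sheets, and let $\varphi\colon\pi_1(\widetilde Y)\to\Gamma$ be a surjection. Choose paths $\alpha_i$ from the base point of $\widetilde Y$ to the $N$ points of its fibre, with $\alpha_1$ constant. Send a loop in $Y$ to the matrix with $(i,j)$-entry $\varphi(\alpha_i\widetilde\gamma\alpha_j^{-1})$ whenever the loop has a lift $\widetilde\gamma$ from the $i$th to the $j$th point. This defines the \defn{induced homomorphism} $\pi_1(Y)\to\Gamma\wr\Sym_N$. It lifts the monodromy of the covering, and its image is full. Suppose that a loop has a transposition as monodromy, and that $\varphi$ kills every component of its preimage. Then the loop is sent to a reflection.

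\subsection{A plane curve}
Each entry of a cuspidal decomposition has the form $\tau^k$, with $\tau$ a half twist and $k\in\{1,2,3\}$. A colouring in $\Sym_N$ is called \defn{admissible} if it consists of transpositions which generate $\Sym_N$ and have product $1$, and if it is not fixed by $\tau$ for any entry $\tau^k$ with $k>1$. By \eqref{eq:ends}, the end colours of $\tau$ are then disjoint if $k=2$, and share one letter if $k=3$. Admissibility is preserved by Hurwitz moves, since these conjugate the entries by braids that fix the colouring.

\begin{lemma}\label{lem:base}
There are integers $d,N\ge3$, a cuspidal decomposition $\bb f$ on $d$ strands and a surjection $\psi\colon F_d\to P\wr\Sym_N$ such that $(\psi(x_1),\dots,\psi(x_d))$ is a colouring of $\bb f$ by reflections, has product $1$, and projects to an admissible colouring in $\Sym_N$.
\end{lemma}

\begin{proof}
Let $X$ be the product of $\PP^1$ and a smooth complex projective curve of genus two. Then $\pi_1(X)$ maps onto $F_2$, and hence onto $P$. Embed $X$ in a projective space, with degree $N\ge3$, and let $f\colon X\to\PP^2$ be a general projection. By \cite{CF11}, its branch curve $D$ has only nodes and cusps. There is one simple ramification point over each smooth point of $D$, there are two over each node, and there is one point of ramification index three over each cusp.

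Let $d$ be the degree of $D$, and let $\bb f$ be its braid monodromy with respect to a general pencil of lines. This is a cuspidal decomposition \cite{Mo81}. Put $Y=\PP^2\setminus D$. By the theorem of Zariski and van Kampen, the meridians in a general line define a surjection $F_d\to\pi_1(Y)$, and they form a colouring of $\bb f$ with product $1$. By the description of the ramification, their monodromies form an admissible colouring.

The composite $\pi_1(f^{-1}(Y))\to\pi_1(X)\to P$ is surjective and kills all small loops around $f^{-1}(D)$. Let $\psi$ be the composite of $F_d\to\pi_1(Y)$ with the induced homomorphism. Then the $\psi(x_i)$ are reflections, and they generate a full subgroup. By Lemma~\ref{lem:wreath}(a), $\psi$ is surjective.
\end{proof}

\subsection{Lifting to a pencil}\label{sub:lift}
We recall the passage from braid monodromies to Lefschetz pencils; see \cite{AK00,Au06}. Let $\bb c$ be a cuspidal decomposition with an admissible colouring $\Theta$. The colouring defines a connected simple branched covering $\Sigma$ of the disc. It has $N$ sheets and $N$ boundary components. Braids fixing $\Theta$ lift to mapping classes of $\Sigma$ that fix the boundary pointwise, and lifting is a homomorphism.

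A half twist which fixes $\Theta$ lifts to the positive Dehn twist about the closed component of the preimage of its arc. An entry $\tau^2$ or $\tau^3$ of $\bb c$ lifts to the identity, because a neighbourhood of the arc of $\tau$ is covered by discs. The full twist lifts to the product of the boundary twists. After deleting identity entries, we thus obtain a pencil decomposition $\bb t(\bb c)$ on $\Sigma$. If $\bb c\sim\bb c'$, then $\bb t(\bb c)\sim\bb t(\bb c')$.

Let $M(\bb c)$ be the total space of the pencil, and let $\widehat\Sigma$ be the closed surface obtained by capping off $\Sigma$. Then $\pi_1(M(\bb c))$ is the quotient of $\pi_1(\widehat\Sigma)$ by the vanishing cycles \cite[Chapter~8]{GS99}. The diffeomorphism type of $M(\bb c)$ is unchanged by Hurwitz moves and by simultaneous conjugation of $\bb t(\bb c)$.

\begin{lemma}\label{lem:pi1}
Let $\bb c$ and $\Theta$ be as above.
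\begin{enumerate}
\item[(a)] Suppose that $\Theta$ lifts to a colouring of $\bb c$ by reflections of $\Gamma\wr\Sym_N$ which have product $1$ and generate a full subgroup. Then $\pi_1(M(\bb c))$ maps onto $\Gamma$.
\item[(b)] Such a lift exists for $\Gamma=\pi_1(M(\bb c))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be the fundamental group of the disc minus the branch points. Let $F'\subseteq F$ be the stabilizer of the first sheet, which is the fundamental group of the unbranched part of $\Sigma$. If $\tau$ is a half twist, then its end colours are the colours of two meridians $a,b\in F$, and $ab$ is a loop around the arc of $\tau$. If $\tau$ is an entry of $\bb c$, then two of the lifts of $ab$ are parallel to its vanishing cycle, and the other lifts bound discs in $\Sigma$.

(a) The colouring defines a homomorphism $\Psi\colon F\to\Gamma\wr\Sym_N$, and taking the $(1,1)$-entry gives a surjection $\varphi\colon F'\to\Gamma$. A loop around a point above a branch point is the square of a meridian, or a meridian fixing the first sheet. It is killed by $\varphi$, because meridians are sent to reflections. The boundary loops are killed because the colouring has product $1$. Finally, if the half twist $\tau$ is an entry of $\bb c$, then $\Psi(a)=\Psi(b)$ by \eqref{eq:ends}. Hence $\Psi(ab)=1$, and $\varphi$ kills the vanishing cycle. So $\varphi$ factors through $\pi_1(M(\bb c))$.

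(b) Let $\Psi$ be induced by the surjection $F'\to\pi_1(M(\bb c))$. It has full image, sends meridians to reflections and kills the boundary loop. If the half twist $\tau$ is an entry of $\bb c$, then all lifts of $ab$ are trivial in $\pi_1(M(\bb c))$. So $\Psi(ab)=1$, that is, $\Psi(a)=\Psi(b)$. For an entry $\tau^2$ or $\tau^3$, admissibility shows that the reflections $\Psi(a)$ and $\Psi(b)$ commute or satisfy the braid relation, respectively. By \eqref{eq:ends}, $\Psi$ defines a colouring.
\end{proof}

\section{The proofs of Theorems~\ref{th:main2} and~\ref{th:main3}}\label{sec:proof2}

\subsection{Cuspidal decompositions}
Let $\bb f$ and $\psi$ be as in Lemma~\ref{lem:base}. We apply Subsection~\ref{sub:reduction} to $\psi$, with $e=d$ and $n=2d$. The tuples $\bb d_w$ and $\bb d_*$ have the form $\bb p(h_1,\dots,h_s)$, with the same $s\ge2$. Put $m=2s$ and
\[
\bb g=(\bb f^{[2]})^{[m]}.
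\]
By Proposition~\ref{prop:multiply}, this is a cuspidal decomposition on $mn$ strands. Its colourings are the tuples $A^{2m}$, where $A$ is a colouring of $\bb f$.

We regard $\B_{2n}$ as the group of braids on the first two cables of $n$ strands. The tuple $\bb g$ contains $m$ disjoint copies of the block $\bb y$. Moving them to the front by Lemma~\ref{lem:blocks}, we get
\[
\bb g\sim(\bb y^m,\bb e),
\]
where each entry of $\bb e$ is an entry of $\bb g$ conjugated by a power of $\rho$. The tuples $\bb y^m$, $\bb d_w$ and $\bb d_*$ all have product $\rho^m$. Hence
\[
\bb c_w=(\bb d_w,\bb e)\qquad\text{and}\qquad\bb c_*=(\bb d_*,\bb e)
\]
are cuspidal decompositions, and $w\mapsto\bb c_w$ is computable.

\begin{proposition}\label{prop:cuspidal}
\begin{enumerate}
\item[(a)] If $w=1$ in $U$, then $\bb c_w\sim\bb c_*$.
\item[(b)] Let $A_w=(\psi_w(x_1),\dots,\psi_w(x_d))$. Then $A_w^{2m}$ is a colouring of $\bb c_w$.
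\item[(c)] Every colouring of $\bb c_*$ has the form $A^{2m}$, with $A$ a colouring of $\bb f$. If $\Omega$ is the group generated by $A$, then $u(A)$ lies in the second centre of $\Omega$ for all $u\in K$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) This follows from Proposition~\ref{prop:trivial}.

(b) The tuple $A_w$ is a colouring of $\bb f$. So $A_w^{2m}$ is a colouring of $\bb g$, and hence of $\bb e$. As $A_w$ has product $1$, the tuple $(A_w,A_w)$ is balanced. Since $\psi_w$ kills $R$ and $r_w$, Proposition~\ref{prop:relators}(b) shows that $A_w^{2m}$ is a colouring of $\bb d_w$.

(c) Since $\bb d_*$ contains the block $\bb y$, a colouring of $\bb c_*$ is a colouring of $(\bb y^m,\bb e)$, and hence of $\bb g$. This gives the first assertion.

The tuple $A$ is fixed by the product $\Delta_d^2$ of $\bb f$. By Lemma~\ref{lem:blocks}, the product of $A$ lies in the centre $Z(\Omega)$. So $(A,A)$ becomes balanced in $\Omega/Z(\Omega)$. By Proposition~\ref{prop:relators}(b), the element $r(A)$ is central in $\Omega/Z(\Omega)$ for all $r$ in the list $(R,r_*)$. This list has normal closure $K$.
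\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main2}]
Apply Proposition~\ref{prop:cuspidal}(c) to the colouring of $\bb c_*$ by the generators of $\pi(\bb c_*)$. Since $K$ has finite index in $F_d$, the second centre of $\pi(\bb c_*)$ has finite index. In particular, $\pi(\bb c_*)$ does not contain $F_2$.

If $w\neq1$ in $U$, then by Proposition~\ref{prop:cuspidal}(b) the group $\pi(\bb c_w)$ maps onto $P_w\wr\Sym_N$. So it contains $F_2$. By Lemma~\ref{lem:invariant}, the tuple $\bb c_w$ is not Hurwitz equivalent to any conjugate of $\bb c_*$. If $w=1$ in $U$, then $\bb c_w\sim\bb c_*$. Hence either of the two algorithms would solve the word problem in $U$.
\end{proof}

\subsection{Lefschetz pencils}
Put $\Theta=(\theta(x_1),\dots,\theta(x_d))^{2m}$. This is an admissible colouring of $\bb g$, because the entries of $\bb g$ which are not half twists come from copies of $\bb f$. The words in $R$ and the words $r_w$, $r_*$ lie in $K$. Hence, by Proposition~\ref{prop:relators}(b), $\Theta$ is also an admissible colouring of $\bb c_*$ and of every $\bb c_w$. We obtain pencil decompositions
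\[
\bb t_w=\bb t(\bb c_w),\qquad\bb t_*=\bb t(\bb c_*)
\]
on one and the same surface $\Sigma$. Let $M_w$ and $M_*$ be their total spaces.

The map $w\mapsto\bb t_w$ is computable. Indeed, the entries of $\bb c_w$ that depend on $w$ are conjugates of the $\tau_i$ by explicit words in the braids $\delta_l^{(1)}$, $p(u_1)^{(1)}$ and $p(u_2)^{(1)}$. These finitely many braids fix $\Theta$, and their lifts can be chosen once and for all.

\begin{proposition}\label{prop:pencil}
\begin{enumerate}
\item[(a)] The vanishing cycles of $\bb t_w$ and $\bb t_*$ are nonseparating.
\item[(b)] The manifold $M_*$ is simply connected.
\item[(c)] If $w=1$ in $U$, then $\bb t_w\sim\bb t_*$. Otherwise $M_w$ is not simply connected.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Each half twist in $\bb g$, $\bb d_w$ or $\bb d_*$ involves at most two consecutive cables of $n$ strands. As $m\ge4$, it misses some cable, and the colours on that cable generate $\Sym_N$. So the complement of a small disc around its arc has connected preimage in $\Sigma$. Hence the vanishing cycle does not separate. The half twists in $\bb e$ are conjugates of those in $\bb g$ by braids fixing $\Theta$, so the same holds for them.

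(b) Let $\Gamma=\pi_1(M_*)$. By Lemma~\ref{lem:pi1}(b), $\Theta$ lifts to a colouring of $\bb c_*$ by reflections that generate a full subgroup $\Omega$ of $\Gamma\wr\Sym_N$. By Proposition~\ref{prop:cuspidal}(c), this colouring has the form $A^{2m}$, and
\[
\Omega\cap\Gamma^N=\{u(A)\mid u\in K\}
\]
lies in the second centre of $\Omega$. Lemma~\ref{lem:wreath}(b) shows that $\Gamma$ is trivial.

(c) The first statement follows from Proposition~\ref{prop:cuspidal}(a). By Proposition~\ref{prop:cuspidal}(b) and Lemma~\ref{lem:pi1}(a), the group $\pi_1(M_w)$ maps onto $P_w$, which is nontrivial if $w\ne1$ in $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main3}]
By Proposition~\ref{prop:pencil}, we have $\bb t_w\sim\bb t_*$ if $w=1$ in $U$. Otherwise the total spaces have different fundamental groups, so $\bb t_w$ is not Hurwitz equivalent to any conjugate of $\bb t_*$. Capping off the boundary preserves Hurwitz equivalence. It replaces the total spaces by their blow-ups at the base points, which have the same fundamental groups. In every case, an algorithm would solve the word problem in $U$.
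\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:symplectic}]
Our pencils have nonempty base locus, and their fibres are irreducible by Proposition~\ref{prop:pencil}(a). By a theorem of Gompf \cite{Go05}, such a pencil determines a symplectic form on its total space, uniquely up to isotopy. If $w=1$ in $U$, then the pencils on $M_w$ and $M_*$ are isomorphic, so these manifolds are symplectomorphic. If $w\ne1$ in $U$, then they are not even homotopy equivalent.
\end{proof}

\begin{thebibliography}{BGRW17}

\bibitem[Au05]{Au05} D.~Auroux, \emph{A stable classification of Lefschetz fibrations}, Geom. Topol. \textbf{9} (2005), 203--217.

\bibitem[Au06]{Au06} D.~Auroux, \emph{Mapping class group factorizations and symplectic $4$-manifolds: some open problems}, in: Problems on mapping class groups and related topics, Proc. Sympos. Pure Math. \textbf{74}, Amer. Math. Soc., 2006, 123--132.

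\bibitem[ADK03]{ADK03} D.~Auroux, S.~K.~Donaldson and L.~Katzarkov, \emph{Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic plane curves}, Math. Ann. \textbf{326} (2003), 185--203.

\bibitem[AK00]{AK00} D.~Auroux and L.~Katzarkov, \emph{Branched coverings of $\mathbb{CP}^2$ and invariants of symplectic $4$-manifolds}, Invent. Math. \textbf{142} (2000), 631--673.

\bibitem[BDSW14]{BDSW14} B.~Baumeister, M.~Dyer, C.~Stump and P.~Wegener, \emph{A note on the transitive Hurwitz action on decompositions of parabolic Coxeter elements}, Proc. Amer. Math. Soc. Ser. B \textbf{1} (2014), 149--154.

\bibitem[BGRW17]{BGRW17} B.~Baumeister, T.~Gobet, K.~Roberts and P.~Wegener, \emph{On the Hurwitz action in finite Coxeter groups}, J. Group Theory \textbf{20} (2017), 103--131.

\bibitem[BV16]{BV16} R.~\.I.~Baykur and J.~Van Horn-Morris, \emph{Topological complexity of symplectic $4$-manifolds and Stein fillings}, J. Symplectic Geom. \textbf{14} (2016), 171--202.

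\bibitem[Be03]{Be03} D.~Bessis, \emph{The dual braid monoid}, Ann. Sci. \'Ecole Norm. Sup. \textbf{36} (2003), 647--683.

\bibitem[BKL98]{BKL98} J.~Birman, K.~H.~Ko and S.~J.~Lee, \emph{A new approach to the word and conjugacy problems in the braid groups}, Adv. Math. \textbf{139} (1998), 322--353.

\bibitem[BW02]{BW02} T.~Brady and C.~Watt, \emph{$K(\pi,1)$'s for Artin groups of finite type}, Geom. Dedicata \textbf{94} (2002), 225--250.

\bibitem[CF11]{CF11} C.~Ciliberto and F.~Flamini, \emph{On the branch curve of a general projection of a surface to a plane}, Trans. Amer. Math. Soc. \textbf{363} (2011), 3457--3471.

\bibitem[Do99]{Do99} S.~K.~Donaldson, \emph{Lefschetz pencils on symplectic manifolds}, J. Differential Geom. \textbf{53} (1999), 205--236.

\bibitem[Go95]{Go95} R.~E.~Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. \textbf{142} (1995), 527--595.

\bibitem[Go05]{Go05} R.~E.~Gompf, \emph{Locally holomorphic maps yield symplectic structures}, Comm. Anal. Geom. \textbf{13} (2005), 511--525.

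\bibitem[GS99]{GS99} R.~E.~Gompf and A.~I.~Stipsicz, \emph{$4$-manifolds and Kirby calculus}, Grad. Stud. Math. \textbf{20}, Amer. Math. Soc., 1999.

\bibitem[KK03]{KK03} V.~M.~Kharlamov and Vik.~S.~Kulikov, \emph{On braid monodromy factorizations}, Izv. Math. \textbf{67} (2003), 499--534.

\bibitem[Ku04]{Ku04} Vik.~S.~Kulikov, \emph{A factorization formula for the full twist of double number of strings}, Izv. Math. \textbf{68} (2004), 125--158.

\bibitem[KT00]{KT00} Vik.~S.~Kulikov and M.~Teicher, \emph{Braid monodromy factorizations and diffeomorphism types}, Izv. Math. \textbf{64} (2000), 311--341.

\bibitem[vdL83]{vdL83} H.~van der Lek, \emph{The homotopy type of complex hyperplane complements}, Ph.D. thesis, Nijmegen, 1983.

\bibitem[LR16]{LR16} J.~B.~Lewis and V.~Reiner, \emph{Circuits and Hurwitz action in finite root systems}, New York J. Math. \textbf{22} (2016), 1457--1486.

\bibitem[LT05]{LT05} E.~Liberman and M.~Teicher, \emph{The Hurwitz equivalence problem is undecidable}, preprint (2005), arXiv:math/0511153.

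\bibitem[Ma58]{Ma58} A.~A.~Markov, \emph{The insolubility of the problem of homeomorphy}, Dokl. Akad. Nauk SSSR \textbf{121} (1958), 218--220.

\bibitem[Mi58]{Mi58} K.~A.~Mihailova, \emph{The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR \textbf{119} (1958), 1103--1105.

\bibitem[Mil92]{Mil92} C.~F.~Miller III, \emph{Decision problems for groups: survey and reflections}, in: Algorithms and classification in combinatorial group theory, Math. Sci. Res. Inst. Publ. \textbf{23}, Springer, 1992, 1--59.

\bibitem[Mo81]{Mo81} B.~Moishezon, \emph{Stable branch curves and braid monodromies}, in: Algebraic geometry (Chicago, 1980), Lecture Notes in Math. \textbf{862}, Springer, 1981, 107--192.

\bibitem[Mo94]{Mo94} B.~Moishezon, \emph{The arithmetic of braids and a statement of Chisini}, in: Geometric topology (Haifa, 1992), Contemp. Math. \textbf{164}, Amer. Math. Soc., 1994, 151--175.

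\bibitem[We20]{We20} P.~Wegener, \emph{On the Hurwitz action in affine Coxeter groups}, J. Pure Appl. Algebra \textbf{224} (2020), 106308.

\bibitem[We26]{We26} P.~Wegener, \emph{Hurwitz equivalence of reflection factorizations in types $B$ and $D$}, preprint (2026), arXiv:2609.27060.

\end{thebibliography}

\end{document}
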